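\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}{Proposition}[section]
\newtheorem{COROL}{Corollary}[section]
\newtheorem{REM}{Remark}[section]
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HP}{\textbf{(HP)}}

\begin{document}

\title[Fluctuations of the anchored Toom interface]{Fluctuation exponents and deviation estimates for the anchored Toom interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the two fluctuation exponents predicted in 1991 by Derrida, Lebowitz, Speer and Spohn for the anchored Toom interface. When the two exchange rates differ, the stationary magnetization of the first $N$ spins has variance of exact order $N^{2/3}$. Its law satisfies a deviation bound and a transport-entropy inequality with the optimal exponent $3/2$. When the rates are equal, the variance is $N^{1/2+o(1)}$ and is at most $N^{1/2}(\log N)^{1/4+o(1)}$, which is the predicted power of the logarithm. The proofs carry a Laplace transform backwards along the transition kernels, as Fathi and Frikha did for stochastic approximation schemes. The main point is that monotonicity of the kernels turns the nonlinear part of the current into a small, state-dependent variance coefficient.
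\end{abstract}
\maketitle

\section{Introduction}

This paper gives non-asymptotic fluctuation bounds for the stationary law of the following Markov chain on spin configurations $\sigma\in\{-1,+1\}^N$. Two rates $\lambda_+,\lambda_->0$ are given, and
\begin{equation}\label{RULE}
\text{each spin }\pm\text{ is exchanged at rate }\lambda_\pm\text{ with the first opposite spin on its right.}
\end{equation}
If there is no such spin, it is flipped. The chain is irreducible. Its stationary laws $\pi_N$ are consistent in $N$, and no product formula for them is known. We study the magnetization
$$
M_N=\sigma_1+\dots+\sigma_N,\qquad \sigma\sim\pi_N,
$$
and we set
$$
p=\frac{\sqrt{\lambda_-}}{\sqrt{\lambda_+}+\sqrt{\lambda_-}},\qquad \bar p=1-p .
$$

Derrida, Lebowitz, Speer and Spohn \cite{DLSSa,DLSSb} obtained \eqref{RULE} as the low noise dynamics of an interface between the two phases of Toom's cellular automaton \cite{Toom}, anchored at the corner of a quadrant. The displacement of the interface at distance $N$ from the corner is $M_N$. An equilibrium interface would have variance of order $N$. From simulations and approximate theories they predicted instead
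\begin{equation}\label{CONJ}
\Var(M_N)\approx N^{2/3}\ \text{ if }\lambda_+\ne\lambda_-,\qquad \Var(M_N)\approx N^{1/2}\ \text{ if }\lambda_+=\lambda_- .
\end{equation}

The closest rigorous work that we know is by Crawford and Kozma \cite{CK}. They bounded the mixing time linearly in $N$, studied the dynamics on $\Z$ and its Bernoulli invariant measures, and showed that the stationary state is locally Bernoulli far from the origin. Local convergence does not detect \eqref{CONJ}, which requires long range correlations to cancel the Bernoulli variance. To our knowledge, neither exponent has been proved before, nor even the bound $\Var(M_N)=o(N)$. We prove both exponents.

\subsection{The Biased Interface}

For $\lambda_+\neq\lambda_-$, the exponent $2/3$ is that of the Kardar--Parisi--Zhang class. Barkema, Ferrari, Lebowitz and Spohn \cite{BFLS} regard $N$ as the time of a growth process and the anchor as a flat initial condition. They give numerical evidence for a GOE Tracy--Widom limit.

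Cube root fluctuations have been proved without exact formulas by coupling stationary systems at nearby densities, see Cator and Groeneboom \cite{CG} and Bal\'azs and Sepp\"al\"ainen \cite{BS}. For particle systems, this method uses an ordering property of second class particles, called microscopic concavity in \cite{BKS}. Sharp tails come from a generating function identity due to Rains \cite{Rains} and to Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}. Landon and Sosoe \cite{LS} extended its use to the exclusion process.

There are two obstacles for \eqref{RULE}. Exchanges have unbounded range, and we know of no microscopic concavity or last passage representation. Also, $\pi_N$ is not a product measure. We keep two ideas from these works: comparison with a system carrying two densities, and, for the lower bound, the generating function identity. The upper bound uses a different argument, described in Section \ref{SEC_LAP}.

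\subsection{The Unbiased Interface}

For $\lambda_+=\lambda_-$ the spin current is odd under a global flip, so its leading nonlinearity is cubic. This term is marginal. Renormalization arguments of Devillard and Spohn \cite{DS} and of Paczuski, Barma, Majumdar and Hwa \cite{PBMH} refine \eqref{CONJ} to $N^{1/2}(\log N)^{1/4}$.

We expand the cubic term over dyadic blocks, as in the Boltzmann--Gibbs principle of Gon\c{c}alves and Jara \cite{GJ}, and sum by parts, as in Jara and Menezes \cite{JM}. This produces a random field of size $\sqrt{\log N}$. The usual estimate by the Dirichlet form costs the square of this field. Monotonicity allows us to pay essentially its first power, which leads to the exponent $1/4$ of the logarithm.

\subsection{Laplace transforms and Transport-Entropy inequalities}\label{SEC_LAP}

Fathi and Frikha \cite{FF} treat Markov schemes whose kernels satisfy a one-step bound of the form
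$$
P_k(e^{\theta f})\le \exp\big(\theta P_kf+C_k\theta^2[f]_1^2\,V\big),
$$
where $[f]_1$ is the Lipschitz modulus and $V$ is an unbounded function of the state. They apply it backwards in time to the iterated kernels, whose Lipschitz moduli they control. They then estimate the contribution of $V$ separately, and this contribution determines the concentration regime.

We follow this plan in continuous time. We integrate the kernels against a slowly varying product measure that travels with the characteristics, a device from Yau's relative entropy method \cite{Yau}. If the Laplace parameter is of size $\varepsilon$ and the profile varies on a length $\ell$, the resulting function $m(s)$ satisfies
\begin{equation}\label{FIRST}
-\frac{d}{ds}\log m(s)\le C\varepsilon\,\la V\ra+\frac{C\varepsilon^2}{\ell}+\text{boundary terms}.
\end{equation}
Here $V$ is a maximal function of the configuration, and $\la\cdot\ra$ is an expectation under a tilted law. In \cite{FF} the coefficient is separated by H\"older's inequality. Here the Lipschitz bounds give directly $\la V\ra\le C\varepsilon(\varepsilon+\ell^{-1/2})$. Integrating \eqref{FIRST} over a time of order $N$ then bounds the logarithmic Laplace transform by $C\varepsilon^3N$.

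For probability measures on $\R$, we write $W_1(\nu,\nu')$ for the supremum of $\int f\,d\nu-\int f\,d\nu'$ over $1$-Lipschitz functions $f$, and $\mathrm{Ent}(\nu|\nu')$ for the relative entropy. Laplace bounds for such $f$ are dual to inequalities between these two quantities \cite{BG}.

\section{Main Results}

Constants $c,C>0$ may change from line to line. They depend only on $p$, and on the exponents $\alpha$ and $q$ where these occur.

\subsection{Unequal rates}

\begin{THM}[Fluctuations of the biased interface]\label{THM_B}
Let $\lambda_+\ne\lambda_-$ and $Z_N=N^{-1/3}\big(M_N-(2p-1)N\big)$. For all $N\ge1$,
\begin{equation}\label{VAR_B}
cN^{2/3}\le \Var(M_N)\le CN^{2/3}.
\end{equation}
More precisely:
\begin{itemize}
\item for all $\theta\in\R$,
\begin{equation}\label{LAP_B}
\log\E[e^{\theta Z_N}]\le C(1+|\theta|^3);
\end{equation}
\item for all $r$ with $C\le r\le cN^{2/3}$,
\begin{equation}\label{LOW_B}
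\P\big(\sgn(\lambda_+-\lambda_-)Z_N\ge r\big)\ge \exp(-Cr^{3/2}).
\end{equation}
\end{itemize}
\end{THM}

\begin{COROL}[Deviation bound and transport-entropy inequality]\label{COR}
In the setting of Theorem \ref{THM_B}, one has $|\E M_N-(2p-1)N|\le CN^{1/3}$ and
$$
\P(|Z_N|\ge r)\le C\exp(-cr^{3/2}),\qquad r\ge0 .
$$
If $\mathcal L_N$ denotes the law of $Z_N$, then every probability measure $\nu$ on $\R$ satisfies
$$
c\,\min\big(W_1(\nu,\mathcal L_N)^2,\ W_1(\nu,\mathcal L_N)^{3/2}\big)\le \mathrm{Ent}(\nu|\mathcal L_N).
$$
\end{COROL}

By \eqref{LOW_B}, the exponent $3/2$ cannot be increased uniformly in $N$.

\subsection{Equal rates}

\begin{THM}[Fluctuations of the unbiased interface]\label{THM_U}
Let $\lambda_+=\lambda_-$ and $\alpha>0$. For all $N\ge2$,
$$
cN^{1/2}\exp\big(-C(\log N)^{1/2+\alpha}\big)\le\Var(M_N)\le CN^{1/2}(\log N)^{1/4+\alpha}.
$$
In particular $\Var(M_N)=N^{1/2+o(1)}$. Moreover, for all $r\ge0$,
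$$
\P\big(|M_N|\ge rN^{1/4}(\log N)^{1/8+\alpha}\big)\le Ce^{-cr}.
$$
\end{THM}

\begin{REM}[What remains open]
The lower bound in Theorem \ref{THM_U} identifies the power of $N$ but not the logarithmic correction. We obtain no limit law in either case. In the biased case, we do obtain that $(Z_N)$ is tight and that all its limit points are non-degenerate.
\end{REM}

\section{Biased Interface: Proof of the Main Results}

A change of time does not affect $\pi_N$, so we assume $\lambda_+\lambda_-=1$. Then $\lambda_+=\bar p/p$ and $\lambda_-=p/\bar p$. Put
$$
\eta_x=\frac{1+\sigma_x}{2},\qquad \bar\eta_x=1-\eta_x,\qquad \xi_x=\eta_x-p,\qquad v=\frac{2}{p\bar p}.
$$
Let $\mu$ be the product Bernoulli$(p)$ law of $\eta$ and let $\zeta(\delta)=\E_\mu[e^{\delta\xi_1}]$. Let $\mu_\delta$ have density $\zeta(\delta)^{-N}\exp(\delta\sum_x\xi_x)$ with respect to $\mu$. Section \ref{SEC_UP} holds for all rates and will be used again in Section \ref{SEC_U}.

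\subsection{Proof of Theorem \ref{THM_B}: upper bounds}\label{SEC_UP}

A \emph{height function} is a vector $h\in\Z^{\{0,\dots,N\}}$ whose increments $\eta_x=h_x-h_{x-1}$ lie in $\{0,1\}$. For $1\le x\le N$, define maps $D_x,U_x$ that leave $h_0,\dots,h_{x-1}$ unchanged and act for $y\ge x$ by
$$
(D_xh)_y=h_y\wedge(h_{x-1}+y-x),\qquad (U_xh)_y=h_y\vee(h_{x-1}+1).
$$
If $\eta_x=1$, then $D_x$ performs the exchange \eqref{RULE} at $x$, and otherwise it does nothing. The map $U_x$ does the same for $\eta_x=0$. We also use two boundary maps, acting for all $y\ge0$ by
$$
(D_0h)_y=h_y\wedge(h_0-1+y),\qquad (U_0h)_y=h_y\vee(h_0+1).
$$
All these maps are nondecreasing in $h$ and commute with the addition of constants.

The \emph{anchored process} $\hat h$ has $\hat h_0=0$. It applies $D_x$ and $U_x$, $x\ge1$, at the rings of independent Poisson clocks of rates $\lambda_+$ and $\lambda_-$. The \emph{process driven by a field} $u(s)$ applies in addition $D_0$ and $U_0$ at rates $e^{u(s)}$ and $e^{-u(s)}$. If the field is a constant $\delta$, then $\mu_\delta$ is invariant for the increments, see \eqref{ADJ}.

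Fix a horizon $T>0$. For later use, we allow the rates at site $x$ to be $\lambda_\pm e^{\pm\gamma_x(s)}$ during $[0,T]$. Only Section \ref{SEC_ULOW} needs $\gamma\ne0$.

The \emph{barrier with parameter} $\delta$ is the driven process $h$ with
$$
u(s)=\delta\ \text{ for }s<0,\qquad u(s)=-\delta\ \text{ for }s\ge0,\qquad h_0(0)=0 .
$$
We run $h$ and $\hat h$ from time $-\infty$ with the same clocks at sites $x\ge1$. This is well defined, because the succession $U_1,\dots,U_N$ sets all increments to $1$ and occurs at arbitrarily early times. At time $0$ the increments of the barrier have law $\mu_\delta$. We write
$$
H=h_N(T)-pN,\qquad X=\hat h_N(T)-pN .
$$
When $\gamma=0$, the variable $2X$ has the law of $M_N-(2p-1)N$.

\begin{PROP}[Comparison with the barrier]\label{P_COMP}
For $\delta\ne0$ there is a random variable $S\ge0$, independent of $X$, such that
$$
\sgn(\delta)(X-H)\le S,\qquad \P(S\ge r)\le 2e^{-2|\delta|r}\quad\text{for all } r\ge0.
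$$
\end{PROP}

\begin{proof}
Let $\delta>0$ and $S=-\inf_{s\le T}h_0(s)$. This variable depends only on the boundary clocks. For $s\geq0$, both $h_0(s)$ and $h_0(-s)$ are random walks that go up at rate $e^\delta$ and down at rate $e^{-\delta}$. For each of them $e^{-2\delta h_0}$ is a martingale, which gives the tail bound.

Since $h_0(s)\to+\infty$ as $s\to-\infty$, the inequality $h\ge\hat h-S$ holds at some negative time. The common moves and $U_0$ preserve it. So does $D_0$, because the new value $h_0'$ satisfies $h_0'+y\ge -S+\hat h_y$. Hence it holds at time $T$.

For $\delta<0$, take $S=\sup_{s\le T}h_0(s)$ and propagate $h\le\hat h+S$ in the same way, using $\hat h_y\ge0$.
\end{proof}

We now set up the backward estimate. Let $0<\varepsilon\le\varepsilon_0$, with $\varepsilon_0$ a small constant, and let $\ell\ge\varepsilon^{-2}$ and $|\theta|\le\varepsilon$. Let $c_x(s)$, $0\le x\le N+1$, and $\gamma_x(s)$, $0\le x\le N$, be smooth on $[0,T]$, and put $d_x=c_x-c_{x+1}$. A dot denotes a time derivative. Our assumption on these profiles is the following.

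\medskip\noindent\HP\ At every time $s\in[0,T]$,
\begin{gather*}
\max_x|c_x|+\sum_x|d_x|\le C\varepsilon,\qquad
\max_x|d_x|+\sum_x|d_x-d_{x-1}|+\sum_x|\dot c_x-\dot\gamma_x-vd_x|\le \frac{C\varepsilon}{\ell},\\
\max_x|\gamma_x|\le\frac1\ell,\qquad \max_x|\gamma_x-\gamma_{x+1}|\le\frac\varepsilon\ell,\qquad \sum_x|\gamma_x-\gamma_{x+1}|\le\varepsilon .
\end{gather*}
In particular, $\kappa_y=|d_y|+|\gamma_y-\gamma_{y+1}|$ satisfies $\sum\kappa_y\le C\varepsilon$ and $\sum\kappa_y^2\le C\varepsilon^2/\ell$.

Consider the process driven by the field $u(s)=c_0(s)+2\theta$, and define
$$
F_s(h)=\E\big[e^{\theta(h_N(T)-pN)}\,\big|\,h(s)=h\big],\qquad
\Omega_s(h)=\mu(\eta)\exp\Big(-2\theta h_0+\sum_{x=1}^N(c_x-\gamma_x)\xi_x\Big).
$$
Since $F_s(h+1)=e^\theta F_s(h)$, the product $F_s^2\Omega_s$ depends only on $\eta$. Set
$$
m(s)=\sum_\eta F_s^2\,\Omega_s,\qquad \nu_s=\frac{F_s^2\,\Omega_s}{m(s)},\qquad g=\frac{d\nu_s}{d\mu}.
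$$
We write $\la\cdot\ra$ and $\|\cdot\|_q$ for the expectation and the $L^q$ norm under $\nu_s$.

Let $1\le y<N$. On the event $\{\eta_y=0,\eta_{y+1}=1\}$, exchanging these two increments raises $h_y$ by one and leaves the other heights unchanged. Call the result $h^y$, with increments $\eta^y$, and put
$$
\nabla_yg=g(\eta^y)-g(\eta),\qquad R_y=F_s(h^y)/F_s(h).
$$
Outside this event put $\nabla_yg=0$ and $R_y=1$. Let $\cE=\sum_y\la(R_y-1)^2\ra$. By exchangeability of $\mu$,
\begin{equation}\label{IBP}
\la(\eta_y-\eta_{y+1})f\ra=\E_\mu[f\,\nabla_yg]\quad\text{if $f$ does not depend on }\eta_y,\eta_{y+1}.
\end{equation}

\begin{PROP}[Lipschitz bounds for the iterated kernels]\label{P_LIP}
Assume \HP, and set $\sgn(0)=1$.
\begin{itemize}
\item[(i)] Flipping one $\eta_x$ changes $\log g$ by at most $C\varepsilon$. Hence the conditional mean of $\xi_x$ under $\nu_s$, given the other spins, is $O(\varepsilon)$, and $|\la\xi_xf\ra|\le C\varepsilon\la|f|\ra$ whenever $f$ does not depend on $\eta_x$.
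\item[(ii)] $\sgn(\theta)\nabla_yg\ge-2\kappa_yg$ and $|\nabla_yg|\le C(|R_y-1|+\kappa_y)g$.
\item[(iii)] $\sum_y\E_\mu|\nabla_yg|\le C\varepsilon$.
\end{itemize}
\end{PROP}

\begin{proof}
Common clocks preserve the relation $h\le h'\le h+1$. For such a pair, $F_s(h')/F_s(h)$ therefore lies between $1$ and $e^\theta$. Changing $\eta_x$ from $0$ to $1$ with $h_0$ fixed gives such a pair, and this proves (i).

The pair $(h,h^y)$ is also of this type, so $R_y$ lies between $1$ and $e^\theta$. Since
$$
g(\eta^y)/g(\eta)=R_y^2\exp(d_y-\gamma_y+\gamma_{y+1}),
$$
we get (ii). It follows that $|\nabla_yg|\le\sgn(\theta)\nabla_yg+4\kappa_yg$. By \eqref{IBP} and (i), $\sum_y\E_\mu\nabla_yg=\la\xi_1-\xi_N\ra=O(\varepsilon)$, which gives (iii).
\end{proof}

We record two consequences of (i). First, for $\varepsilon_0$ small, the length of the run of equal spins containing a given site has a geometric tail under $\nu_s$, uniformly in all parameters. Second, suppose that each $f_x$ depends only on the spins strictly to the right of $x$. Then, for $q\ge2$,
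\begin{equation}\label{MART}
\Big\|\max_y\Big|\sum_{x\ge y}\xi_xf_x\Big|\Big\|_q\le C\Big(\sum_x\|f_x\|_q^2\Big)^{1/2}+C\varepsilon\sum_x\|f_x\|_q .
\end{equation}
To see this, reveal the spins from right to left. The inequalities of Burkholder, Doob and Minkowski bound the martingale part of the sum, and (i) bounds its compensator.

The current is expressed through the variables
$$
\rho_x^+=\lambda_+\!\sum_{y=x+1}^N\!\eta_{x+1}\cdots\eta_y+\eta_{x+1}\cdots\eta_N-1,\qquad
\rho_x^-=\lambda_-\!\sum_{y=x+1}^N\!\bar\eta_{x+1}\cdots\bar\eta_y+\bar\eta_{x+1}\cdots\bar\eta_N-1,
$$
and $Y_x=\rho_x^+/\bar p+\rho_x^-/p$, for $0\le x\le N$. They depend only on the spins to the right of $x$, have bounded moments of every order under $\nu_s$, and vanish for $x=N$. We have $\rho^+_{x-1}=p\rho_x^++\xi_x(1/p+\rho_x^+)$ and $\rho^-_{x-1}=\bar p\rho_x^--\xi_x(1/\bar p+\rho_x^-)$. Therefore
\begin{equation}\label{SERIES}
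\rho_x^+=\sum_{i=1}^{N-x}p^{i-1}\xi_{x+i}\Big(\frac1p+\rho^+_{x+i}\Big),\qquad
\rho_x^-=-\sum_{i=1}^{N-x}\bar p^{\,i-1}\xi_{x+i}\Big(\frac1{\bar p}+\rho^-_{x+i}\Big).
\end{equation}

\begin{PROP}[One-step estimate]\label{P_STEP}
Assume \HP\ and let $Q=\sum_{x=1}^Nd_x\xi_xY_x$. Then
$$
-\frac{d}{ds}\log m(s)\le 2\cosh c_N-2\cosh u+2\sum_{x=0}^{N-1}d_x\gamma_x+\la Q\ra-c\,\cE+\frac{C\varepsilon^2}{\ell}.
$$
\end{PROP}

The proof is a computation with the generator, given in Appendix \ref{APP}. Proposition \ref{P_LIP}(i) alone gives $\la Q\ra=O(\varepsilon^2)$, which would only yield a variance of order $N$. The next proposition gains a further factor $\varepsilon$.

\begin{PROP}[Control of the quadratic current]\label{P_QUAD}
Assume \HP\ and let $V=\max_y|\sum_{x=y}^Nd_xY_x|$, the maximum being over $1\le y\le N$. Then
$$
|\la Q\ra|\le C\varepsilon\la V\ra,\qquad \la V\ra\le C\varepsilon(\varepsilon+\ell^{-1/2})\le C\varepsilon^2 .
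$$
\end{PROP}

\begin{proof}
Call a sequence $B=(B_x)_{1\le x\le N+1}$ \emph{adapted} if $B_{N+1}=0$ and each $B_x$ depends only on the spins strictly to the right of $x$. On such sequences define the linear form
$$
\Lambda(B)=\Big\la\sum_{x=1}^N\xi_x(B_x-B_{x+1})\Big\ra=\la\xi_1B_1\ra-\sum_{y=1}^{N-1}\E_\mu[B_{y+1}\nabla_yg].
$$
The second expression follows from summation by parts and \eqref{IBP}.

If $B\ge0$, the second expression and Proposition \ref{P_LIP}(i),(ii) give
\begin{equation}\label{POS}
\sgn(\theta)\Lambda(B)\le C\varepsilon\la B_1\ra+2\sum_y\kappa_y\la B_{y+1}\ra\le C\varepsilon\la\max_xB_x\ra .
\end{equation}
If $B$ is nonincreasing in $x$, the first expression and Proposition \ref{P_LIP}(i) give
\begin{equation}\label{MON}
|\Lambda(B)|\le C\varepsilon\sum_x\la B_x-B_{x+1}\ra=C\varepsilon\la B_1\ra .
\end{equation}
Now take $B_x=\sum_{y=x}^Nd_yY_y$, so that $\Lambda(B)=\la Q\ra$. Its running maximum $B^*_x=\max_{y\ge x}|B_y|$ is adapted and nonincreasing, with $B_1^*=V$. Apply \eqref{POS} to $B^*\pm B$ and \eqref{MON} to $B^*$. This gives
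$$
\pm\sgn(\theta)\Lambda(B)=\sgn(\theta)\big(\Lambda(B^*\pm B)-\Lambda(B^*)\big)\le C\varepsilon\la V\ra .
$$

By \eqref{SERIES}, $Y_x=\sum_{i\ge1}\xi_{x+i}f_{i,x+i}$, where $f_{i,y}$ depends only on the spins to the right of $y$ and $\|f_{i,y}\|_2\le Ce^{-ci}$. We apply \eqref{MART} for each $i$ and sum over $i$. The result is $\la V\ra\le C(\sum d_x^2)^{1/2}+C\varepsilon\sum|d_x|$, and \HP\ completes the proof.
\end{proof}

We will use the following standard formula. If the intensities of finitely many independent Poisson clocks are changed from $r_j(s)$ to $r_j'(s)$ on $[0,T]$, the density $\mathcal D$ of the new law with respect to the old one satisfies
\begin{equation}\label{GIRS}
\E[\mathcal D^2]=\exp\Big(\sum_j\int_0^T\frac{(r_j'-r_j)^2}{r_j}\,ds\Big).
\end{equation}

\begin{PROP}[Laplace transform of the barrier]\label{P_LAP}
Let $N^{-1/3}\le\varepsilon\le\varepsilon_0$, $\ell=\varepsilon N$, $T=(N+\ell)/v$ and $\gamma=0$. For $|\delta|,|\theta|\le\varepsilon$, the barrier with parameter $\delta$ satisfies
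$$
\log\E[e^{\theta H/2}]\le C\varepsilon^3N .
$$
\end{PROP}

\begin{proof}
Fix a smooth nondecreasing function $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Take $c=c^0$, where
\begin{equation}\label{PROFILE}
c^0_x(s)=\delta-2(\delta+\theta)\chi\Big(\frac{vs-x}{\ell}\Big).
\end{equation}
Assumption \HP\ follows from Taylor's formula.

For $0\le x\le N$ we have $c_x(0)=\delta$ and $c_x(T)+2\theta=-\delta$. Let $\E^u$ refer to the process driven by $u=c_0+2\theta$, started at time $0$ from $\mu_\delta$ with $h_0=0$. Using Jensen's inequality for the second relation, we get
\begin{equation}\label{ENDS}
m(T)=\zeta(-\delta)^N,\qquad m(0)\ge\zeta(\delta)^N\,\E^u\big[e^{\theta(h_N(T)-pN)}\big]^2 .
\end{equation}
When $\ell\le vs\le N$ we have $c_N=\delta$ and $u=-\delta$. Hence
\begin{equation}\label{BDRY}
\int_0^T|\cosh c_N-\cosh u|\,ds+\int_0^T(u+\delta)^2\,ds\le C\varepsilon^2\ell .
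\end{equation}
By Propositions \ref{P_STEP} and \ref{P_QUAD}, $\log m(0)-\log m(T)\le C\varepsilon^3N$. Also $\log\zeta(-\delta)-\log\zeta(\delta)=O(\varepsilon^3)$. Thus \eqref{ENDS} gives
$$
\log\E^u[e^{\theta(h_N(T)-pN)}]\le C\varepsilon^3N .
$$
Finally we replace the field $u$ by the constant $-\delta$, using the Cauchy--Schwarz inequality, \eqref{GIRS} and \eqref{BDRY}.
\end{proof}

We can now prove \eqref{LAP_B}. Take $\delta=\theta=\pm\varepsilon$. Proposition \ref{P_COMP} gives $\theta X\le\theta H+\varepsilon S$ and $\E[e^{\varepsilon S/2}]\le2$. Therefore
\begin{equation}\label{TRANSFER}
\E[e^{\theta X/4}]^2\le 2\,\E[e^{\theta H/2}].
\end{equation}
With Proposition \ref{P_LAP}, this shows that
\begin{equation}\label{LAPX}
\log\E[e^{tX}]\le C(1+|t|^3N)
\end{equation}
for $N^{-1/3}\le4|t|\le\varepsilon_0$. Jensen's inequality extends the bound to smaller $|t|$. For larger $|t|$, and for bounded $N$, it follows from $|X|\le N$. This proves \eqref{LAP_B}. In particular $\E[Z_N^2]\le C$, which gives the upper bound in \eqref{VAR_B}.

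\subsection{Proof of Theorem \ref{THM_B}: lower bounds}

Flipping all spins if necessary, we assume $\lambda_+>\lambda_-$, that is, $p<1/2$. The next statement is the analogue for our model of the identity of \cite{Rains,EJS}.

\begin{PROP}[An exact Laplace transform]\label{P_EXACT}
For $\delta>0$, $\gamma=0$ and every $T$, the barrier with parameter $-\delta$ satisfies
$$
\E[e^{2\delta H}]=\big(\zeta(\delta)/\zeta(-\delta)\big)^N .
$$
\end{PROP}

\begin{proof}
For $s\ge0$, the walk $h_0$ goes down at rate $e^{\delta}$ and up at rate $e^{-\delta}$. The martingale $e^{2\delta h_0(s)}$ is the density that interchanges these two rates. Under the new law the field equals $-\delta$, so the initial law $\mu_{-\delta}$ of the increments is preserved. Since $H=h_0(T)+\sum_x\xi_x(T)$, the expectation equals $\E_{\mu_{-\delta}}[\exp(2\delta\sum_x\xi_x)]$.
\end{proof}

We have $\log\zeta(\delta)-\log\zeta(-\delta)=p\bar p(1-2p)\delta^3/3+O(\delta^5)$. Let $\delta$ be smaller than a suitable constant, and suppose that $k=\delta^3N\ge1$. Choose $T$ as in Proposition \ref{P_LAP} with $\varepsilon=8\delta$. The barrier with parameter $-\delta$ then satisfies
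$$
\E[e^{2\delta H}]\ge e^{ck},\qquad \E[e^{4\delta H}]\le e^{Ck}.
$$
By the Cauchy--Schwarz inequality and the tail bound on $S$, there is a constant $C_1$ such that
$$
\E[e^{2\delta H};\,S>C_1k/\delta]\le2 .
$$
The same tail bound gives $\E[e^{2\delta S};\,S\le C_1k/\delta]\le1+4C_1k$. Since $H\le X+S$ and $S$ is independent of $X$,
$$
e^{ck}-2\le(1+4C_1k)\,\E[e^{2\delta X}].
$$
Thus $\E[e^{2\delta X}]\ge e^{ck/2}$ once $k$ exceeds a constant.

On the other hand, $\E[e^{4\delta X}]\le e^{Ck}$ by \eqref{LAPX}. The Paley--Zygmund inequality yields
$$
\P\big(X\ge ck^{2/3}N^{1/3}\big)\ge e^{-Ck},\qquad C\le k\le cN ,
$$
which is \eqref{LOW_B}. Now fix $r$ larger than $1+\sup_N|\E Z_N|$ and large enough for \eqref{LOW_B} to apply. This gives $\Var(Z_N)\ge c$ for large $N$. For the finitely many remaining $N$, the variance is positive by irreducibility. \qed

\subsection{Proof of Corollary \ref{COR}}

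The bound on the mean follows from $\E[Z_N^2]\le C$. The deviation bound follows from \eqref{LAP_B} and Markov's inequality.

Let $f$ be $1$-Lipschitz and let $Z_N'$ be an independent copy of $Z_N$. For $\theta\ge0$, Jensen's inequality and symmetry give
$$
\E\big[e^{\theta(f(Z_N)-\E f(Z_N))}\big]\le\E\cosh\big(\theta(Z_N-Z_N')\big)\le\exp\big(C(\theta^2\vee\theta^3)\big).
$$
Here we used \eqref{LAP_B}, together with $\cosh(\theta t)-1\le\theta^2(\cosh t-1)$ for $\theta\le1$. The entropy inequality now gives
$$
\theta W_1(\nu,\mathcal L_N)\le\mathrm{Ent}(\nu|\mathcal L_N)+C(\theta^2\vee\theta^3),
$$
and we optimize over $\theta$. \qed

\section{Unbiased Interface: Proof of the Main Results}\label{SEC_U}

Here $p=1/2$, $\xi_x=\sigma_x/2$, $v=8$, and $\zeta$ is even. We fix $\alpha>0$ and may assume that $N$ is large.

\subsection{Proof of Theorem \ref{THM_U}: upper bounds}

The following estimate replaces Proposition \ref{P_QUAD}.

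\begin{PROP}[Control of the cubic current]\label{P_CUB}
Assume \HP\ with $\ell=\varepsilon^{-2}$, and suppose that $d$ vanishes outside an interval of length $\ell\log\ell$. Then
$$
|\la Q\ra|\le C\ell^{-2}(\log\ell)^{1/2+\alpha}+C\ell^{-1}\cE^{1/2}.
$$
\end{PROP}

\begin{proof}
We extend $\mu$ and $\nu_s$ by independent uniform spins at sites $x\le0$. Then \eqref{IBP} and \eqref{MART} remain valid, with $|\nabla_0g|\le C\varepsilon g$ and $\nabla_yg=0$ for $y<0$. We first construct a decomposition
\begin{equation}\label{DECOMP}
Q=\sum_{y<N}(\sigma_{y+1}-\sigma_y)B_y+\mathcal R .
\end{equation}
In it, $B_y$ does not depend on $\sigma_y,\sigma_{y+1}$, at most $C\ell\log\ell$ of the $B_y$ are nonzero, and for every $q\ge2$,
\begin{equation}\label{BBOUND}
\|B_y\|_q\le C\frac{\varepsilon}{\ell}\sqrt{\log\ell},\qquad \la|\mathcal R|\ra\le C\ell^{-2}.
\end{equation}

\smallskip\emph{Step 1: reduction to monomials.} Two applications of \eqref{SERIES} give
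$$
Y_x=\sum_{i,j\ge1,\ x+i+j\le N}2^{-i-j}\sigma_{x+i}\sigma_{x+i+j}(8+Y_{x+i+j}).
$$
We insert this formula twice in $Q$. Then $Q$ becomes a sum, over $r\in\{3,5\}$ and integers $0=n_1<\dots<n_r=n$, of terms
\begin{equation}\label{MONO}
2^{-n}\sum_{x=n+1}^Nd_{x-n}\,\sigma_{x-n_1}\cdots\sigma_{x-n_r}\,f_x .
\end{equation}
Here $f_x=4$ if $r=3$, and $f_x=4+Y_x/2$ if $r=5$. There are at most $Cn^3$ terms for each $n$. Those with $n>\ell$ are placed in $\mathcal R$. For $n\le\ell$ we drop the factor $2^{-n}$, and it suffices to prove \eqref{BBOUND} for one term, allowing an extra factor $n$.

\smallskip\emph{Step 2: dyadic averaging.} Set
$$
A_k(x)=2^{-k}\sum_{2^k\le i<2^{k+1}}\sigma_{x-i}.
$$
Define $k_0\le k_1$ by $2^{k_0-1}\le n<2^{k_0}$ and $2^{k_1-1}\le\ell<2^{k_1}$. By \eqref{MART}, $\|A_k(x)\|_q\le C2^{-k/2}$ for $k\le k_1+5$.

We use the following elementary fact. If two averages of spins are supported in an interval $I$, their difference is a linear combination of the $\sigma_{y+1}-\sigma_y$ with $y,y+1\in I$, with coefficients in $[-1,1]$.

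In \eqref{MONO}, replace $\sigma_{x-n_j}$ by $A_{k_0+j-1}(x)$, successively for $j=r,r-1,\dots,1$. Each replacement involves an interval of length $O(n)$ on which the other factors, including $f_x$, do not depend. The errors therefore have the form \eqref{DECOMP}, and they contribute at most $Cn\varepsilon/\ell$ to $\|B_y\|_q$.

Next, for $k_0\le k<k_1$, use the identity
$$
A_k\cdots A_{k+r-1}-A_{k+1}\cdots A_{k+r}=\sum_{j=k}^{k+r-1}(A_j-A_{j+1})\prod_{\substack{k\le i\le k+r\\ i\ne j,j+1}}A_i .
$$
In each summand, the product and $f_x$ do not depend on the interval that supports $A_j$ and $A_{j+1}$. So scale $k$ gives a contribution $B_y^{(k)}$ of the required form. It is a sum of $O(2^k)$ terms. Each term is the product of a deterministic coefficient $O(\varepsilon/\ell)$, a factor $f_x$, and $r-1$ averages over disjoint blocks. These blocks have length comparable to $2^k$ and lie within distance $C2^k$ of $y$.

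What is left at scale $k_1$ goes into $\mathcal R$. Its $L^1$ norm is at most $C\ell^{-3/2}\sum|d_x|\le C\ell^{-2}$.

\smallskip\emph{Step 3: summing the scales.} For $r=5$, H\"older's inequality gives $\|B_y^{(k)}\|_q\le C2^{-k}\varepsilon/\ell$, which is summable in $k$.

For $r=3$, the factor $f_x$ is constant, so $B_y^{(k)}$ is a quadratic form in the spins with no diagonal terms. Its coefficients are $O(2^{-k}\varepsilon/\ell)$ and are supported within distance $C2^k$ of $y$. Hence
$$
\sum_kB_y^{(k)}=\sum_{a<b}G_{ab}\sigma_a\sigma_b,\qquad |G_{ab}|\le\frac{C\varepsilon}{\ell}\,\frac{\mathbf 1\{|a-y|+|b-y|\le C\ell\}}{1+|a-y|+|b-y|}.
$$
For a sum of $O(\ell)$ terms, the last term of \eqref{MART} is at most a constant times the preceding one, because $\varepsilon^2\ell=1$. We apply \eqref{MART} to the sum over $a$ and then to the sum over $b$. The $L^q$ norm is at most
$$
C\Big(\sum_{a<b} G_{ab}^2\Big)^{1/2}\le C\frac\varepsilon\ell\sqrt{\log\ell}.
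$$
This proves \eqref{BBOUND}.

\smallskip\emph{Step 4: conclusion.} By \eqref{IBP}, $|\la Q-\mathcal R\ra|\le2\sum_y\E_\mu|B_y\nabla_yg|$. Put $b=(\varepsilon/\ell)(\log\ell)^{1/2+\alpha}$. The term $y=0$ is at most $C\varepsilon b$. By Proposition \ref{P_LIP}(iii), so is the total contribution of the events $\{|B_y|\le b\}$.

Using \eqref{BBOUND} with $q=2+2/\alpha$, we get
$$
\sum_y\la B_y^2;\,|B_y|>b\ra\le C\ell\log\ell\cdot\frac{\varepsilon^2}{\ell^2}(\log\ell)^{1-\alpha(q-2)}=C\ell^{-2}.
$$
By Proposition \ref{P_LIP}(ii) and the Cauchy--Schwarz inequality, the events $\{|B_y|>b\}$ contribute at most $C\ell^{-1}(\cE+\ell^{-2})^{1/2}$. Since $\varepsilon b=\ell^{-2}(\log\ell)^{1/2+\alpha}$, the proof is complete.
\end{proof}

From now on we take
$$
\ell=N^{1/2}(\log N)^{1/4+\alpha/2},\qquad \varepsilon=\ell^{-1/2},\qquad T=(N+\ell)/v .
$$
We insert Proposition \ref{P_CUB} in Proposition \ref{P_STEP} and use $C\ell^{-1}\cE^{1/2}-c\,\cE\le C\ell^{-2}$. Integration over $[0,T]$ gives
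\begin{equation}\label{INT}
\log\frac{m(0)}{m(T)}\le C+2\int_0^T\Big(\cosh c_N-\cosh u+\sum_{x=0}^{N-1}d_x\gamma_x\Big)ds .
\end{equation}
Take $\gamma=0$ and the profile \eqref{PROFILE} with $\delta=\theta=\pm\varepsilon$. Then \eqref{ENDS}, \eqref{BDRY} and \eqref{GIRS} give $\E[e^{\theta H/2}]\le C$. By \eqref{TRANSFER},
$$
\E\exp\Big(\frac{|X|}{4\sqrt\ell}\Big)\le C .
$$
Both upper bounds of Theorem \ref{THM_U} follow.

\subsection{Proof of Theorem \ref{THM_U}: lower bound}\label{SEC_ULOW}

We bias the clocks in a tube around the characteristic line $x=vs$. We show that this moves the interface by $\sqrt\ell$, and then estimate the cost of the change of measure.

Let $a\in(0,1]$ and $K\ge1$ be constants to be chosen, and let $N$ be large in terms of $K$. Until they are chosen, the other constants do not depend on $a$ or $K$. Put $\theta=\varepsilon$, $\delta=a\varepsilon$, $L=K^2\ell$, $\gamma_*=K/(\varepsilon T)$ and
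$$
\gamma_x(s)=\gamma_*\Psi(vs-x),\qquad \Psi(t)=\chi\Big(1+\frac tL\Big)-\chi\Big(\frac{t-\ell}{L}\Big).
$$
Thus $0\le\Psi\le1$, $\Psi=1$ on $[0,\ell]$, and $\Psi=0$ outside $[-L,\ell+L]$. With $c^0$ as in \eqref{PROFILE}, take
$$
c_x(s)=c_x^0(s)+\beta_x(s),\qquad \beta_x(s)=s\dot\gamma_x(s).
$$
Regarding $x$ as a real variable, we have $\dot c-\dot\gamma=-v\,\partial_xc$ and $|\partial_x^j\beta|\le C\varepsilon K^{-1}L^{-j}$ for $j=0,1,2$. Consequently \HP\ and the support condition of Proposition \ref{P_CUB} hold. Moreover, for every time $s$ and every site $y$,
\begin{equation}\label{BUMP}
\sum_x|\beta_x(s)|+\int_0^T|\beta_y|\le\frac{CK}{\varepsilon},\qquad \sum_x\beta_x(s)^2+\int_0^T\beta_y^2\le C,\qquad \sum_x\gamma_x(s)\le1 .
\end{equation}
We now estimate the terms of \eqref{INT}.

\begin{itemize}
\item \emph{Bulk term.} The differences $c^0_x-c^0_{x+1}$ are nonpositive, and $\gamma_x\ge\gamma_*/2$ wherever they are nonzero. Their sum over $0\le x<N$ equals $-2(\delta+\theta)$ when $\ell\le vs\le N$, which holds for a time at least $T/2$. So they contribute at most $-K$ to \eqref{INT}. The differences of $\beta$ contribute at most $CT\gamma_*\varepsilon/K= C$.

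\item \emph{Boundary term.} If $\beta_N(s)\ne0$ then $c_N^0(s)=\delta$, and if $\beta_0(s)\neq0$ then $c_0^0(s)+2\theta=-\delta$. By \eqref{BDRY} and \eqref{BUMP}, the hyperbolic cosines contribute at most $C(aK+1)$. Also $\int_0^T(u+\delta)^2ds\le C$.

\item \emph{Endpoints.} We have $m(T)=\prod_x\zeta(-\delta+\beta_x(T)-\gamma_x(T))$ and $\beta(0)=0$. Hence \eqref{BUMP} gives
$$
m(T)\le\zeta(\delta)^Ne^{C(aK+1)},\qquad m(0)\ge e^{-1}\zeta(\delta)^N\,\E^u\big[e^{\varepsilon(h_N(T)-pN)}\big]^2 .
$$
\end{itemize}

Altogether,
$$
2\log\E^u\big[e^{\varepsilon(h_N(T)-pN)}\big]\le-K+C(aK+1).
$$
Fix $a$ so that $Ca\le1/2$, and replace the field $u$ by $-\delta$ using \eqref{GIRS}. Writing $\P^\gamma$ for the law with biased clocks, we obtain $\E^\gamma[e^{\varepsilon H/2}]\le Ce^{-K/8}$. Proposition \ref{P_COMP} now gives
$$
\P^\gamma\Big(X>-\frac1\varepsilon\Big)\le\P\Big(S\ge\frac2\delta\Big)+\P^\gamma\Big(H>-\frac1\varepsilon-\frac2\delta\Big)\le2e^{-4}+Ce^{1/a-K/8}.
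$$
Fix $K$ so that the right-hand side is at most $1/2$.

By \eqref{GIRS}, the density of $\P^\gamma$ with respect to the unbiased law has second moment at most $\exp(C\gamma_*^2LT)$. Here
$$
\gamma_*^2LT=K^4\ell^2/T\le C(\log N)^{1/2+\alpha}.
$$
The Cauchy--Schwarz inequality therefore gives, for the unbiased interface,
$$
\P\big(X\le-\sqrt\ell\,\big)\ge\tfrac14\exp\big(-C(\log N)^{1/2+\alpha}\big).
$$
Since $\E X=0$ by symmetry and $\ell\ge N^{1/2}$, the lower bound of Theorem \ref{THM_U} follows. \qed

\appendix
\section{Technical results}\label{APP}

\subsection{The adjoint generator}

Let $\mathcal A$ be the generator of the driven process at time $s$. Let $\mathcal A^\dagger$ be its adjoint for the counting measure on height functions. For $1\le y\le N+1$, let $a(y)$ be the last site $x<y$ with $\eta_x=0$, and let $b(y)$ be the last site $x<y$ with $\eta_x=1$. Either is set to $0$ if there is no such site. We claim that
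\begin{equation}\label{ADJ}
\begin{split}
\frac{\mathcal A^\dagger\Omega}{\Omega}={}&\sum_{y=1}^N\lambda_+e^{\gamma_y}\eta_y\big(e^{c_{a(y)}-c_y}-1\big)+\sum_{y=1}^N\lambda_-e^{-\gamma_y}\bar\eta_y\big(e^{c_y-c_{b(y)}}-1\big)\\
&+e^{c_{a(N+1)}}+e^{-c_{b(N+1)}}-2\cosh u .
\end{split}
\end{equation}

Indeed, $\Omega$ is proportional to $e^{-2\theta h_0}\prod_xz_x^{\eta_x}$, where $z_x=e^{c_x-\gamma_x}/\lambda_+$. The nontrivial downward moves that lead to a given $h$ are of two kinds.
\begin{itemize}
\item For each $y\le N$ with $\eta_y=1$, the move $D_{a(y)}$ has brought a particle (an increment equal to $1$) from $a(y)$ to $y$.
\item The move $D_{a(N+1)}$ has sent a particle from $a(N+1)$ out of the system.
\end{itemize}
For a departure site $x\ge1$, the rate times the weight of the particle is $\lambda_+e^{\gamma_x}z_x=e^{c_x}$. For $x=0$, the previous value of $h_0$ was larger by one, and the corresponding factor is $e^{u-2\theta}=e^{c_0}$. Arrival at $y\le N$ divides this factor by $z_y$. Subtracting the total downward rate $\sum_y\lambda_+e^{\gamma_y}\eta_y+e^u$ gives the downward terms of \eqref{ADJ}. The upward terms are obtained by exchanging the roles of $0$ and $1$.

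For $\theta=0$, $\gamma=0$ and $c\equiv u\equiv\delta$, the right-hand side of \eqref{ADJ} vanishes. This proves the invariance of $\mu_\delta$.

\subsection{Proof of Proposition \ref{P_STEP}}

The backward equation $\dot F=-\mathcal AF$ gives $\partial_s(F^2)=-\mathcal A(F^2)+\Gamma$. Here $\Gamma(h)$ is the sum, over all moves $h\to h'$, of the rate times $(F(h')-F(h))^2$. Keeping only the moves $h\to h^y$, we get $\sum_\eta\Gamma\,\Omega\ge c\,m\,\cE$. The rates are invariant under addition of constants, so we may pass to the adjoint in sums taken modulo constants. Therefore
\begin{equation}\label{DERIV}
-\frac{\dot m}{m}\le\Big\la\frac{\mathcal A^\dagger\Omega}{\Omega}-\sum_{x=1}^N(\dot c_x-\dot\gamma_x)\xi_x\Big\ra-c\,\cE .
\end{equation}
We write $f\simeq f'$ when $|\la f-f'\ra|\le C\varepsilon^2/\ell$.

\smallskip\emph{Linearization.} For $1\le y\le N$,
$$
\eta_y(c_{a(y)}-c_y)=\sum_{x=0}^{y-1}d_x\,\eta_{x+1}\cdots\eta_y .
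$$
By the Cauchy--Schwarz inequality and the geometric tails of the runs,
$$
\sum_y\la\eta_y(c_{a(y)}-c_y)^2\ra\le C\sum_x d_x^2\le C\varepsilon^2/\ell .
$$
Similarly $\la|c_{a(N+1)}-c_N|\ra\le C\varepsilon/\ell$. Since $\max|c_x|\le C\varepsilon$, this gives
$$
e^{c_{a(N+1)}}\simeq e^{c_N}+\sum_{x=0}^{N-1}d_x\,\eta_{x+1}\cdots\eta_N .
$$
The terms with $b$ are treated in the same way.

In the coefficient of $d_x$ we may replace $e^{\pm\gamma_y}$ by $1\pm\gamma_x$. Indeed, the difference is $O(\ell^{-2}+|y-x|\varepsilon/\ell)$, the runs have geometric tails, and $\sum|d_x|\le C\varepsilon$. We may also multiply the terms $d_x\eta_{x+1}\cdots\eta_N$ and $d_x\bar\eta_{x+1}\cdots\bar\eta_N$ by $1\pm\gamma_x$, at a total cost $O(\varepsilon/\ell^2)$. Hence \eqref{ADJ} becomes
$$
\frac{\mathcal A^\dagger\Omega}{\Omega}\simeq2\cosh c_N-2\cosh u+\sum_{x=0}^{N-1}d_x\Big(\rho_x^+-\rho_x^-+\gamma_x(2+\rho_x^++\rho_x^-)\Big).
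$$
By \eqref{SERIES} and Proposition \ref{P_LIP}(i), $\la\rho_x^\pm\ra=O(\varepsilon)$. So the part containing $\gamma$ is $\simeq2\sum_xd_x\gamma_x$.

\smallskip\emph{Removal of the linear term.} By \eqref{SERIES},
$$
\sum_{x=0}^{N-1}d_x\rho_x^+=\sum_{y=1}^Nd_y^+\xi_y\Big(\frac1p+\rho_y^+\Big),\qquad d_y^+=\sum_{i=1}^yp^{i-1}d_{y-i}.
$$
Assumption \HP\ gives $\sum_y|d_y^+-d_y/\bar p|\le C\varepsilon/\ell$. Proposition \ref{P_LIP}(i) gives $\la\xi_y(1/p+\rho_y^+)\ra=O(\varepsilon)$. So we may replace $d_y^+$ by $d_y/\bar p$. The same argument applies to $\rho^-$, and we obtain
$$
\sum_{x=0}^{N-1}d_x(\rho_x^+-\rho_x^-)\simeq\sum_{y=1}^Nd_y\xi_y\Big(\frac{2}{p\bar p}+Y_y\Big)=v\sum_{y=1}^Nd_y\xi_y+Q .
$$
Finally, $\sum_x(\dot c_x-\dot\gamma_x-vd_x)\xi_x\simeq0$ by \HP\ and Proposition \ref{P_LIP}(i). Inserting these estimates in \eqref{DERIV} completes the proof. \qed

\end{document}
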